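\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
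\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Closed points on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected variety of dimension $n$ over a field $K$ of characteristic zero. We show that $X$ has a closed point of degree at most $(2n+2)^n$, and in fact a dominant rational map to $\bP^n_K$ of degree at most $(2n+2)^n$. Until now, a bound depending only on $n$ was available only through the boundedness of Fano varieties, and was not explicit. Our proof uses neither this theorem nor the minimal model program. As applications, we show that (i) every finite abelian group acting on a smooth projective rationally connected $n$-fold has an orbit with at most $(2n+2)^n$ points, and (ii) every rationally connected fibration of relative dimension $n$, over a base of any dimension, has a rational multisection of degree at most $(2n+2)^n$. The main step is a birationality criterion for adjoint linear systems in which the only obstructions are fibrations defined over the ground field.
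\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a field of characteristic zero, and let $X$ be a $K$-variety. How large an extension of $K$ is needed to give $X$ a rational point? For torsors under algebraic groups, and for their flag varieties, this question has been studied since the work of Grothendieck~\cite{Gro58}. The torsion index $t(G)$ of a split reductive group $G$ bounds the index of every $G$-torsor, that is, the greatest common divisor of the degrees of its closed points. It is harder to find a \emph{single} closed point of small degree. Totaro did this for $E_8$ in~\cite{Tot04}. Ofek, Reichstein and Scavia~\cite{ORS26} did it for torsors over fields of iterated Laurent series, and deduced that every finite abelian subgroup of $G$ has a toral subgroup of index dividing $t(G)$.

In this paper we study the same question for all rationally connected varieties. This class contains the smooth compactifications of all homogeneous spaces of connected affine groups, as well as all Fano manifolds.

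\subsection{Zero-cycles and closed points}
By analogy with $t(G)$, let $\tau_n$ be the least common multiple of the indices of all smooth projective rationally connected $n$-folds over all fields of characteristic zero. The Riemann--Roch theorem and a standard example give
\begin{equation}\label{e.tau}
\tau_n=\prod_{p \text{ prime}} p^{\lfloor n/(p-1)\rfloor};
\end{equation}
see Proposition~\ref{prop.lower}. This says nothing about individual closed points. A homogeneous space can have index $1$ and no rational point~\cite{Flo04}. Voisin~\cite{Voi25} showed that there is no bound on the least odd degree of a closed point on a quartic threefold of index $1$. Our main result is as follows.

\begin{theorem}\label{thm.main}
Let $K$ be a field of characteristic zero, and let $X$ be a smooth projective rationally connected $K$-variety of dimension $n$. Then there exists a dominant rational map $X\dashrightarrow \bP^n_K$, defined over $K$, of degree at most $(2n+2)^n$. In particular, the closed points of degree at most $(2n+2)^n$ are Zariski dense in $X$.
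\end{theorem}

The least degree of a dominant rational map $X\dashrightarrow\bP^n_K$ is called the \emph{degree of irrationality} $\irr_K(X)$. Its study over non-closed fields was proposed in~\cite[Problem 4.8]{BDELU17}. Even for $K=\bC$, it is unbounded on Fano manifolds as $n$ grows~\cite{CS20}.

It is known that $\irr_K(X)$ is bounded by \emph{some} function of $n$. One runs the minimal model program and applies Birkar's theorem~\cite{Bir21} on the boundedness of Fano varieties; see, e.g., \cite[Lemma 6.3]{OC26}. To our knowledge, no explicit bound valid in all dimensions has appeared, either for $\irr_K(X)$ or for the least degree of a closed point, and Theorem~\ref{thm.main} is new also for $K=\bC$. Note that an effective form of Birkar's theorem would not by itself give a bound of our size: the anticanonical degree of a terminal Fano $n$-fold of Picard rank one can be doubly exponential in $n$; see~\cite{Kas13}.

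We have $(2n+2)^n\leqslant (2e)^n\tau_n$. Thus passing from zero-cycles to closed points costs at most an exponential factor in the universal bound. We do not claim that Theorem~\ref{thm.main} is optimal: the examples in Section~\ref{sect.lower} show only that $(2n+2)^n$ cannot be replaced by a number less than $2^n$.

\subsection{Finite abelian groups}
Let $G$ be a reductive group over an algebraically closed field of characteristic zero, with Borel subgroup $B$. A finite subgroup of $G$ is toral if and only if it fixes a point of $G/B$. Hence \cite[Theorem 1.1]{ORS26} says that every finite abelian subgroup of $G$ has an orbit on $G/B$ whose size divides $t(G)$. We prove the following counterpart for rationally connected varieties.

\begin{theorem}\label{thm.abelian}
Let $k$ be an algebraically closed field of characteristic zero, and let $A$ be a finite abelian group acting on a smooth projective rationally connected $k$-variety $X$ of dimension $n$. Then some subgroup of $A$ of index at most $(2n+2)^n$ fixes a point of $X$.
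\end{theorem}

If $A$ is a $p$-group, then Riemann--Roch already gives a subgroup of index dividing $\tau_n$ with a fixed point; cf.~\cite{KZ24}. As in~\cite{ORS26}, the difficulty is to find one point which works for all primes at once. Further consequences of Theorem~\ref{thm.main}, for multisections, homogeneous spaces and reduction modulo $p$, are given in Corollary~\ref{cor.applications}.

\subsection{Adjoint linear systems and fibrations}
Let $X$ be a smooth projective $K$-variety. By a \emph{fibration of $X$ over $K$} we mean a dominant rational map $X\dashrightarrow Y$ of $K$-varieties whose generic fibre is geometrically integral of dimension $r\geqslant1$. We allow $Y=\Spec(K)$. If $M$ is a divisor on $X$, the \emph{$M$-degree} of the fibration is the intersection number $(M^r\cdot V)$, where $V\subset X_{K(Y)}$ is the closure of the generic fibre. We will deduce Theorem~\ref{thm.main} from the following result, in which $X$ need not be rationally connected.

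\begin{theorem}\label{thm.adjoint}
Let $K$ be a field of characteristic zero, and let $X$ be a smooth projective $K$-variety of dimension $n\geqslant1$. Let $M$ be a base point free divisor on $X$ such that the morphism defined by $|M|$ is birational onto its image. Then at least one of the following holds.
\begin{enumerate}
\item The rational map defined by $|K_X+M|$ is birational onto its image.
\item There exists a fibration of $X$ over $K$, of some relative dimension $r\geqslant 1$, whose $M$-degree is at most $\bigl(2n(1+\frac1r)\bigr)^r$.
\end{enumerate}
\end{theorem}

For $X=\bP^n$ and $M=\cO(n+1)$, (1) fails and every $r$-dimensional subvariety has $M$-degree at least $(n+1)^r$. So the bound in (2) is optimal up to a factor of $4^r$. If $X$ is uniruled, then (1) cannot be iterated forever; this is the classical termination of adjunction. Hence (2) must eventually occur, and Theorem~\ref{thm.main} follows by induction on the dimension.

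The principle that a lack of positivity at a general point produces a fibration goes back to Nadel~\cite{Nad91}; see also Hwang and Keum~\cite{HK03}. We construct the fibration differently, by minimizing a functional on valuations. This functional is a finite-dimensional version of the $H$-functional used in K-stability by Han and Li~\cite{HL24} and by Blum, Liu, Xu and Zhuang~\cite{BLXZ23}. We also borrow from that subject the use of bases compatible with two filtrations~\cite{AZ22}, the convexity of log discrepancies~\cite{XZ21}, and the idea that optimal valuations have a unique minimal centre~\cite{Zhu21}. The last step of the proof is modelled on the work of Musta\c{t}\u{a} and Schwede~\cite{MS14} on Frobenius--Seshadri constants.

Theorem~\ref{thm.adjoint} is close in spirit to the recent results on Fujita's freeness conjecture~\cite{Han26,OAI26}. We do not use them, and we claim no priority for applying valuative functionals to adjoint systems. What matters for our applications is that the obstruction in (2) is a fibration, and that it is defined over $K$.

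\section{Notation and Preliminaries}\label{sect.prelim}

\subsection{Notational conventions}
Throughout, $K$ is a field of characteristic zero. A $K$-variety is a geometrically integral separated $K$-scheme of finite type. It is called rationally connected, or uniruled, if it is so over $\overline K$. We fix an algebraically closed field $\Omega$ of infinite transcendence degree over $K$. If $X$ is a variety over a subfield $F\subset\Omega$, a point of $X(\Omega)$ is \emph{generic over $F$} if it maps to the generic point of $X$. Any two points of a $K$-variety which are generic over $K$ are conjugate under $\Aut(\Omega/K)$. For $a\in\bN^r$ we write $|a|=a_1+\dots+a_r$.

\subsection{Valuations}
We refer to~\cite{JM12} for the following facts. Let $U$ be a smooth affine $\Omega$-variety. By a \emph{valuation} we always mean a quasi-monomial valuation $v$ of $\Omega(U)$. Thus there are a proper birational morphism $\pi\colon Y\to U$ with $Y$ smooth, a point $\eta\in Y$, and a regular system of parameters $t_1,\dots,t_e$ of $\cO_{Y,\eta}$, such that $v$ is monomial in the $t_i$ with weights $\alpha_i>0$. The trivial valuation ($e=0$) is allowed. The \emph{log discrepancy} of $v$ is
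\[
A_U(v)=\alpha_1+\dots+\alpha_e+v(K_{Y/U}),
\]
and its \emph{centre} $c(v)\subset U$ is the closure of $\pi(\eta)$. For $x\in U(\Omega)$, we let $\Val_x$ be the set of valuations whose centre \emph{contains} $x$. If $\fa$ is a non-zero ideal vanishing at $x$, then
\begin{equation}\label{e.lct}
\lct_x(\fa)=\min\{A_U(v)/v(\fa)\mid v\in\Val_x,\ v(\fa)>0\}.
\end{equation}

Let $f_1,\dots,f_N\in\cO(U)$ be non-zero, and let $(Y,D)$ be a log resolution of their product. Here $D$ is a simple normal crossings divisor containing the exceptional locus and the zeros of the $f_i$. Each stratum $S$ of $D$ determines a closed simplicial cone of valuations, monomial in the equations of the components of $D$ which contain $S$. On this cone the functions $v\mapsto A_U(v)$ and $v\mapsto v(f_i)$ are linear, and the first is proper. Let $\Sigma_x(Y,D)\subset\Val_x$ be the union of the cones for which $x\in\pi(S)$. Retraction onto these cones gives:
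\begin{equation}\label{e.retraction}
\begin{gathered}
\text{for every $v\in\Val_x$ there exists $v'\in\Sigma_x(Y,D)$ such that}\\
A_U(v')\leqslant A_U(v)\quad\text{and}\quad v'(f_i)=v(f_i)\ \text{ for all $i$.}
\end{gathered}
\end{equation}

The next lemma is a form of the convexity property discovered by Xu and Zhuang~\cite{XZ21}. It rests on the summation formula for multiplier ideals,
\begin{equation}\label{e.summation}
\cJ\bigl((\fa_1+\dots+\fa_N)^t\bigr)=\sum_{t_1+\dots+t_N=t,\ t_i\geqslant0}\cJ(\fa_1^{t_1}\cdots\fa_N^{t_N}),
\end{equation}
due to Takagi~\cite{Tak06} and Jow and Miller~\cite[Corollary 2]{JoM08}.

\begin{lemma}\label{lem.sum}
Let $v,w\in\Val_x$, and let $f_1,\dots,f_N\in\cO(U)$ be non-zero. Then there exists $u\in\Val_x$ such that $A_U(u)\leqslant A_U(v)+A_U(w)$ and $u(f_i)\geqslant v(f_i)+w(f_i)$ for all $i$.
\end{lemma}

\begin{proof}
Set $\lambda_i=v(f_i)+w(f_i)$. We may discard the $f_i$ with $\lambda_i=0$, and assume that some $f_i$ remain. These vanish at $x$. Choose rational numbers $0<\mu_i\leqslant\lambda_i$ and an integer $b>0$ such that every $b/\mu_i$ is an integer. Let $\fa$ be the ideal generated by the $f_i^{b/\mu_i}$.

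If $0<t<\lct_x(\fa)$, then $\cJ(\fa^t)$ is trivial at $x$. By~\eqref{e.summation}, there exist $t_i\geqslant0$ with sum $t$ such that $\cJ(\prod_i f_i^{t_ib/\mu_i})$ is trivial at $x$. Therefore
\[
A_U(v)+A_U(w)\geqslant\sum_i\frac{t_ib}{\mu_i}\bigl(v(f_i)+w(f_i)\bigr)\geqslant tb.
\]
It follows that $b\lct_x(\fa)\leqslant A_U(v)+A_U(w)$. By~\eqref{e.lct}, there exists $u\in\Val_x$ with $u(\fa)=b$ and $A_U(u)=b\lct_x(\fa)$. Thus $u(f_i)\geqslant\mu_i$ for all $i$. By~\eqref{e.retraction} we may take $u$ in $\Sigma_x(Y,D)$, where $(Y,D)$ does not depend on the $\mu_i$. The subset of $\Sigma_x(Y,D)$ where $A_U\leqslant A_U(v)+A_U(w)$ is compact, so we may let $\mu_i$ tend to $\lambda_i$.
\end{proof}

Let $R\subset\cO(U)$ be a finite-dimensional $\Omega$-subspace. A basis of $R$ is \emph{compatible} with $v$ if each subspace $\{s\in R\mid v(s)\geqslant\lambda\}$ is spanned by a subset of the basis. Any two flags in $R$ are split by a common basis, so any two valuations admit a common compatible basis. As $s_1,\dots,s_N$ ranges over all bases of $R$, the sum $\sum_i e^{-v(s_i)}$ takes its least value at the compatible ones.

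\subsection{Two counting lemmas}

\begin{lemma}\label{lem.counting}
Let $r\geqslant 1$, and let $P,Q\subset\bN^r$ be non-empty finite sets. Then
\begin{enumerate}
\item $|P+Q+\{0,1\}^r|^{1/r}\geqslant|P|^{1/r}+|Q|^{1/r}$,
\item $\displaystyle\frac1{|P|}\sum_{a\in P}|a|\geqslant\frac r{r+1}\bigl(r!\,|P|\bigr)^{1/r}-\frac r2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\widehat P=P+[0,1]^r$. This set has volume $|P|$. The sum $\widehat P+\widehat Q$ has volume $|P+Q+\{0,1\}^r|$, so (1) is the Brunn--Minkowski inequality.

The mean of $u_1+\dots+u_r$ over $\widehat P$ is the left hand side of (2) plus $r/2$. Among the subsets of $\bR^r_{\geqslant0}$ of volume $|P|$, this mean is least for the simplex $u_1+\dots+u_r\leqslant(r!\,|P|)^{1/r}$. There it equals $\frac r{r+1}(r!\,|P|)^{1/r}$.
\end{proof}

\begin{lemma}\label{lem.hilbert}
Let $V\subset\bA^N_\Omega$ be a subvariety of dimension $r\geqslant1$ and degree at least $d$. For $l\geqslant d$, the restrictions to $V$ of the polynomials of degree at most $l$ form a vector space of dimension at least $d(l-d)^r/r!$.
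\end{lemma}

\begin{proof}
Let $z_1,\dots,z_r,w$ be general linear forms. Then $\Omega(V)$ has degree $\deg(V)$ over $\Omega(z_1,\dots,z_r)$, and $w$ is a primitive element. Hence the functions $z^aw^i$ with $|a|\leqslant l-d$ and $0\leqslant i<d$ are linearly independent.
\end{proof}

\section{A canonical fibration}\label{sect.fibration}

In Sections~\ref{sect.fibration}--\ref{sect.frobenius}, $X$ and $M$ are as in Theorem~\ref{thm.adjoint}. We may assume that $M$ is effective. Then $\cV=H^0(X,\cO(M))$ is a $K$-subspace of $K(X)$ which contains $1$ and generates $K(X)$ as a field. Choose a dense affine open subset $U\subset X\smallsetminus M$ on which a basis of $\cV$ defines an immersion into affine space. We work on $U_\Omega$, and abbreviate $A_{U_\Omega}$ to $A_U$.

Let $\cV^m$ be the $K$-span of the products of $m$ elements of $\cV$, and set $R_m=\cV^m\otimes_K\Omega$. We have $R_m\subset R_{m+1}$, and there is a constant $C$ such that $\dim R_m\leqslant Cm^n$ for all $m\geqslant1$. For every $x\in U(\Omega)$, the maximal ideal $\fm_x$ is generated near $x$ by elements of $R_1$.

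Fix a real number $\kappa>2$. For a valuation $v$ and a basis $s_1,\dots,s_N$ of $R_m$ compatible with $v$, set
\[
Z_m(v)=\sum_{i=1}^Ne^{-v(s_i)},\qquad \Phi_m(v)=\kappa m\,A_U(v)+\log Z_m(v).
\]
As noted in Section~\ref{sect.prelim}, for an \emph{arbitrary} basis $s_1,\dots,s_N$ of $R_m$ we have
\begin{equation}\label{e.any-basis}
\Phi_m(v)\leqslant\kappa m\,A_U(v)+\log\sum_{i=1}^Ne^{-v(s_i)}.
\end{equation}

\begin{lemma}\label{lem.existence}
For every $x\in U(\Omega)$, the function $\Phi_m$ attains its infimum on $\Val_x$. The minimum has the same value $h_m$ for all $x$ which are generic over $K$, and
\begin{equation}\label{e.h-bound}
0\leqslant h_m\leqslant n\log m+\log C.
\end{equation}
\end{lemma}

\begin{proof}
Fix a basis $s=(s_1,\dots,s_N)$, and let $\phi(s)$ be the infimum over $v\in\Val_x$ of the right hand side of~\eqref{e.any-basis}. Since $1\in R_m$, some $s_i$ does not vanish at $x$, so the logarithm in~\eqref{e.any-basis} is non-negative. By~\eqref{e.retraction}, $\phi(s)$ is attained on one of the cones of a log resolution $(Y,D)$ of $s_1\cdots s_N$. The minimum on a cone depends only on the integer vectors
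\[
\bigl(A_U(\ord_{D'}),\ \ord_{D'}(s_1),\ \dots,\ \ord_{D'}(s_N)\bigr)
\]
of the components $D'$ of $D$ which span it. There are at most $n$ such components.

The bases of $R_m$ are parametrized by a variety. A log resolution of the total space of a family restricts to log resolutions of the fibres over a dense open subset of the base. By noetherian induction, we may therefore choose $(Y,D)$ for each $s$ so that only finitely many vectors occur in all. Hence $\phi$ takes finitely many values. As $\inf\Phi_m=\inf_s\phi(s)$, the first assertion follows.

The second assertion holds because $\Aut(\Omega/K)$ preserves $\Phi_m$. The upper bound in~\eqref{e.h-bound} is obtained by evaluating $\Phi_m$ at the trivial valuation.
\end{proof}

We call a valuation in $\Val_x$ at which the minimum is attained a \emph{minimizer at $x$}.

\begin{lemma}\label{lem.centre}
There exists a minimizer at $x$ whose centre is contained in the centre of every minimizer at $x$.
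\end{lemma}

\begin{proof}
Let $v$ and $w$ be minimizers at $x$. It suffices to find a minimizer $u$ at $x$ with $c(u)\subset c(v)\cap c(w)$. Choose a basis $s_1,\dots,s_N$ of $R_m$ compatible with both $v$ and $w$. Apply Lemma~\ref{lem.sum} to $v/2$ and $w/2$, and to the collection consisting of the $s_i$ and of non-zero generators of the ideals of $c(v)$ and $c(w)$. The resulting valuation $u\in\Val_x$ is positive on these generators, so $c(u)\subset c(v)\cap c(w)$. By~\eqref{e.any-basis} and the Cauchy--Schwarz inequality,
\[
\Phi_m(u)\leqslant\kappa m\,\frac{A_U(v)+A_U(w)}2+\log\sum_ie^{-v(s_i)/2}e^{-w(s_i)/2}\leqslant\frac{\Phi_m(v)+\Phi_m(w)}2.\qedhere
\]
\end{proof}

We denote this smallest centre by $V_m(x)$. It contains $x$, and
\begin{equation}\label{e.equivariance}
V_m(\sigma x)=\sigma V_m(x)\qquad\text{for all }\sigma\in\Aut(\Omega/K).
\end{equation}
In particular, $\dim V_m(x)$ is the same for all $x$ which are generic over $K$.

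\begin{lemma}\label{lem.fibration}
Let $x$ be generic over $K$, and suppose that $V=V_m(x)$ has dimension $r\geqslant1$. Then there exists a fibration of $X$ over $K$, of relative dimension $r$, whose $M$-degree is the degree of $V$ in the affine embedding given by $\cV$.
\end{lemma}

\begin{proof}
Let $F\subset\Omega$ be the field of definition of $V\subset U_\Omega$ over $K$. Recall that an element of $\Aut(\Omega/K)$ preserves $V$ if and only if it acts trivially on $F$. Write $V_F$ for the corresponding subvariety of $U_F$, and choose $y\in V_F(\Omega)$ generic over $F$. A closed $K$-subscheme of $U$ which contains $y$ contains $V$, and hence $x$. Thus $y$ is a point of $U$ which is generic over $K$.

Let $v$ be a minimizer at $x$ with centre $V$. Then $v\in\Val_y$ and $\Phi_m(v)=h_m$, so $v$ is a minimizer at $y$. Therefore $V_m(y)\subset V$. Comparing dimensions, we see that $V_m(y)=V$. By~\eqref{e.equivariance}, every automorphism of $\Omega$ over $K(y)$ preserves $V$. Since $\operatorname{char}(K)=0$, this implies that $F\subset K(y)$, and so $K(y)=F(y)\simeq F(V_F)$.

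Identifying $K(y)$ with $K(X)$, we obtain a subfield $F\subset K(X)$. It defines a dominant rational map over $K$ whose generic fibre is birational to the geometrically integral variety $V_F$, and has closure $V_F$ in $U_F$. The $M$-degree of this fibration is $\deg(V)$, because $|M|$ is base point free and embeds $U$.
\end{proof}

We now record what happens when $V_m(x)$ is a point.

\begin{lemma}\label{lem.point}
Suppose that $V_m(x)=\{x\}$. Then there exist positive integers $j,b,N$ and a non-zero $f\in R_j$ such that
\begin{equation}\label{e.star}
2(j+b)<N\qquad\text{and}\qquad\lct_x(f\cdot\fm_x^b)<\frac1N<\lct_x(f).
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be a minimizer at $x$ with centre $\{x\}$, and let $(s_i)$ be a basis of $R_m$ compatible with $v$. Set $c_i=e^{-v(s_i)}/(\kappa mZ_m(v))$, so that $m\sum_ic_i=1/\kappa$.

Let $w\in\Val_x$ and $\eps>0$. Apply Lemma~\ref{lem.sum} to $v$ and $\eps w$. By~\eqref{e.any-basis} and the minimality of $v$,
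\[
\Phi_m(v)\leqslant\kappa m\bigl(A_U(v)+\eps A_U(w)\bigr)+\log\sum_ie^{-v(s_i)-\eps w(s_i)},
\]
with equality for $\eps=0$. Differentiating at $\eps=0$ gives
\begin{equation}\label{e.lc}
\sum_ic_i\,w(s_i)\leqslant A_U(w)\qquad\text{for all }w\in\Val_x.
\end{equation}
Similarly, differentiating $t\mapsto\Phi_m(tv)$ at $t=1$ gives $\sum_ic_i\,v(s_i)=A_U(v)$.

Choose a rational number $\eta>0$ with $1/\kappa+\eta<1/2$. Since $v(\fm_x)>0$, there are rational numbers $0<c_i'<c_i$ such that
\begin{equation}\label{e.non-lc}
\sum_ic_i'\,v(s_i)+\eta\,v(\fm_x)>A_U(v).
\end{equation}
Let $N$ be a common denominator of $\eta$ and the $c_i'$. Set $f=\prod_is_i^{Nc_i'}$, $j=mN\sum_ic_i'$ and $b=N\eta$. Then $(j+b)/N<1/2$. The two inequalities for the thresholds follow from~\eqref{e.non-lc} and~\eqref{e.lc}, respectively.
\end{proof}

\section{The degree of the fibres}\label{sect.degree}

The purpose of this section is to prove the following.

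\begin{proposition}\label{prop.degree}
Let $d_1,\dots,d_n$ be integers such that $d_r>\bigl(\kappa n(1+\frac1r)\bigr)^r$ for all $r$. Assume that, for every $r$, every fibration of $X$ over $K$ of relative dimension $r$ has $M$-degree at least $d_r$. Then there exists $m\geqslant1$ such that $V_m(x)=\{x\}$ for all $x$ which are generic over $K$.
\end{proposition}

The idea is that a positive-dimensional centre of large degree forces $h_m$ to grow faster than~\eqref{e.h-bound} allows. For an integer $l>\max_rd_r$, set
\[
L=l+n\qquad\text{and}\qquad\gamma=\min_{1\leqslant r\leqslant n}\ \frac r{r+1}\,d_r^{1/r}\,(l-d_r).
\]
By our assumption on the $d_r$, we may fix $l$ so large that
\begin{equation}\label{e.gamma}
\gamma>\kappa nL.
\end{equation}

\begin{claim}\label{claim.growth}
Let $m>L$, and let $x$ be generic over $K$. If $\dim V_m(x)\geqslant1$, then
\[
h_m-h_{m-L}\geqslant\log\Bigl(1+\frac\gamma{\kappa m+1/2}\Bigr).
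\]
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop.degree}, assuming Claim~\ref{claim.growth}]
If the proposition fails, then the claim applies to every $m>L$. Summing over $m=2L,3L,\dots,tL$, we obtain
\[
h_{tL}\geqslant\frac\gamma{\kappa L}\log t-O(1)\qquad\text{as }t\to\infty.
\]
In view of~\eqref{e.gamma}, this contradicts~\eqref{e.h-bound}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim.growth}]
Let $v$ be a minimizer for $\Phi_m$ at $x$ with centre $V=V_m(x)$, and let $r=\dim V$. By Lemma~\ref{lem.fibration}, $\deg(V)\geqslant d_r$. We divide the proof into four steps.

\smallskip
(1) \emph{Initial exponents.} For $\lambda\geqslant0$, let $\gr^\lambda$ be the quotient of $\{g\in\cO_{U,V}\mid v(g)\geqslant\lambda\}$ by $\{g\in\cO_{U,V}\mid v(g)>\lambda\}$. This is a vector space over $\Omega(V)$. For $m'\leqslant m$, let $W_\lambda(m')\subset\gr^\lambda$ be the image of $\{s\in R_{m'}\mid v(s)\geqslant\lambda\}$. Then $W_\lambda(m')\subset W_\lambda(m)$, and
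\[
Z_{m'}(v)=\sum_\lambda e^{-\lambda}\dim_\Omega W_\lambda(m').
\]
For each of the finitely many $\lambda$ with $W_\lambda(m)\neq0$, choose elements $g_{\lambda,1},g_{\lambda,2},\ldots\in R_m$ of value $\lambda$ whose classes $\bar g_{\lambda,j}$ form a basis of the $\Omega(V)$-span of $W_\lambda(m)$. Every element of $W_\lambda(m)$ is then uniquely of the form $\sum_jf_j\,\bar g_{\lambda,j}$ with $f_j\in\Omega(V)$. The coefficients $f_j$ which occur span a finite-dimensional $\Omega$-space.

Choose a model $\pi\colon Y\to U_\Omega$ and a simple normal crossings divisor $D\subset Y$, containing the exceptional locus, such that $v$ is monomial with positive weights in the equations $t_1,\dots,t_e$ of the components of $D$ through a stratum $S$. Then $\pi(S)=V$. Now choose $y\in V(\Omega)$ generic over a finitely generated extension of $K$ over which all these data are defined. Then:
\begin{itemize}
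\item $y$ is a point of $U$ which is generic over $K$, as in the proof of Lemma~\ref{lem.fibration};
\item $V$ is smooth at $y$, and all the coefficients $f_j$ are regular at $y$;
\item there is a point $y'\in S$ above $y$, at which $S\to V$ is smooth, and which lies only on those components of $D$ that contain $S$.
\end{itemize}
Choose $z_1,\dots,z_r\in R_1$ which restrict to a regular system of parameters of $\cO_{V,y}$, and expand the $f_j$ as power series in $z$. Order the terms $z^a\bar g_{\lambda,j}$ first by $|a|$, then lexicographically in $a$, and then by $j$. The \emph{initial term} of a non-zero element of $W_\lambda(m)$ is the least term which occurs in it. Let $P_{\lambda,j}(m')\subset\bN^r$ be the set of all $a$ such that $z^a\bar g_{\lambda,j}$ is the initial term of an element of $W_\lambda(m')$. The number of initial terms of a subspace equals its dimension, so
\begin{equation}\label{e.Z}
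Z_{m'}(v)=\sum_{\lambda,j}e^{-\lambda}\,|P_{\lambda,j}(m')|.
\end{equation}
From now on we consider only the pairs $(\lambda,j)$ with $P_{\lambda,j}(m)\neq\emptyset$; the others do not contribute to~\eqref{e.Z}. Set
\[
p_{\lambda,j}=\frac{e^{-\lambda}\,|P_{\lambda,j}(m)|}{Z_m(v)},\qquad
\rho_{\lambda,j}=|P_{\lambda,j}(m)|^{1/r},\qquad
\rho=\sum_{\lambda,j}p_{\lambda,j}\,\rho_{\lambda,j}.
\]
Note that $\sum p_{\lambda,j}=1$.

\smallskip
(2) \emph{An upper bound for $\rho$.} Let $\xi$ be the generic point of the component through $y'$ of the fibre of $S\to V$ over $y$. Then $t_1,\dots,t_e,z_1,\dots,z_r$ is a regular system of parameters of $\cO_{Y,\xi}$. For $\eps>0$, let $v_\eps$ be the monomial valuation in these parameters with $v_\eps(t_i)=v(t_i)$ and $v_\eps(z_i)=\eps$. Its centre on $U$ is $\{y\}$, and $v_\eps\geqslant v$ on $\cO_{U,y}$. Since $K_{Y/U}$ is given at $\xi$ by a monomial in the $t_i$, we have $A_U(v_\eps)=A_U(v)+r\eps$.

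Suppose that $s\in R_m$ has value $v(s)=\lambda$, and that its class $\sum_jf_j\,\bar g_{\lambda,j}$ has initial exponent $a$. Then every $f_j$ vanishes at $y$ to order at least $|a|$. Lift $f_j$ to an element $\tilde f_j$ of the ideal $(z_1,\dots,z_r)^{|a|}\cO_{U,y}$. The difference $s-\sum_j\tilde f_j\,g_{\lambda,j}$ lies in $\cO_{U,y}$ and has $v$-value greater than $\lambda$. Hence
\[
v_\eps(s)\geqslant\lambda+\eps|a|\qquad\text{for all sufficiently small }\eps>0.
\]
Choose a basis of $R_m$ compatible with $v$ in which each initial term occurs exactly once. Since $y$ is generic over $K$, we have $h_m\leqslant\Phi_m(v_\eps)$. So~\eqref{e.any-basis} gives, for small $\eps$,
\[
h_m\leqslant\kappa m\bigl(A_U(v)+r\eps\bigr)+\log\sum_{\lambda,j}\ \sum_{a\in P_{\lambda,j}(m)}e^{-\lambda-\eps|a|},
\]
with equality for $\eps=0$. Differentiating at $\eps=0$ and using Lemma~\ref{lem.counting}(2), we obtain
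\[
\kappa mr\geqslant\sum_{\lambda,j}\frac{p_{\lambda,j}}{|P_{\lambda,j}(m)|}\sum_{a\in P_{\lambda,j}(m)}|a|\geqslant\frac r{r+1}(r!)^{1/r}\rho-\frac r2.
\]
In other words,
\begin{equation}\label{e.rho}
(r!)^{1/r}\rho\leqslant(r+1)(\kappa m+1/2).
\end{equation}

\smallskip
(3) \emph{A lower bound for the growth of $Z_m(v)$.} Let $Q\subset\bN^r$ be the set of initial exponents at $y$ of the non-zero restrictions to $V$ of elements of $R_l$. Set $\beta=|Q|^{1/r}$. By Lemma~\ref{lem.hilbert},
\begin{equation}\label{e.beta}
(r!)^{1/r}\beta\geqslant d_r^{1/r}(l-d_r).
\end{equation}
The square-free monomials in $z_1,\dots,z_r$ lie in $R_n$. Multiplication by an element $g\in R_L$ maps $W_\lambda(m-L)$ into $W_\lambda(m)$, and acts on $\gr^\lambda$ as the scalar $g|_V$. Therefore
\[
P_{\lambda,j}(m-L)+Q+\{0,1\}^r\subset P_{\lambda,j}(m).
\]
Write $t=\beta/\rho_{\lambda,j}$. If $P_{\lambda,j}(m-L)$ is non-empty, then Lemma~\ref{lem.counting}(1) shows that $t<1$ and
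\[
\frac{|P_{\lambda,j}(m-L)|}{|P_{\lambda,j}(m)|}\leqslant(1-t)^r\leqslant\frac1{1+rt}=\frac{\rho_{\lambda,j}}{\rho_{\lambda,j}+r\beta}.
\]
The inequality between the outer terms also holds if $P_{\lambda,j}(m-L)$ is empty. The function $u\mapsto u/(u+r\beta)$ is concave for $u>0$. Hence~\eqref{e.Z} and Jensen's inequality give $Z_{m-L}(v)/Z_m(v)\leqslant\rho/(\rho+r\beta)$. Together with~\eqref{e.rho} and~\eqref{e.beta}, this yields
\begin{equation}\label{e.ratio}
\frac{Z_m(v)}{Z_{m-L}(v)}\geqslant1+\frac{r\beta}\rho\geqslant1+\frac\gamma{\kappa m+1/2}.
\end{equation}

\smallskip
(4) \emph{Conclusion.} We have $h_m=\Phi_m(v)$ and $h_{m-L}\leqslant\Phi_{m-L}(v)$. Thus
\[
h_m-h_{m-L}\geqslant\kappa L\,A_U(v)+\log\frac{Z_m(v)}{Z_{m-L}(v)},
\]
and the claim follows from~\eqref{e.ratio}, because $A_U(v)\geqslant0$.
\end{proof}

\section{Proof of Theorem~\ref{thm.adjoint}}\label{sect.frobenius}

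It remains to pass from~\eqref{e.star} to the birationality of $|K_X+M|$. We do this by reduction modulo $p$. The following lemma is a variant, at the level of function fields, of~\cite[Theorem 3.1(iii)]{MS14}.

\begin{lemma}\label{lem.gram}
Let $X$ be a smooth projective variety over a perfect field $k$ of characteristic $p$, and let $E=k(X)$. Let $M$ be an effective divisor on $X$, and let $\cV\subset H^0(X,\cO(M))$ be a subspace which contains $1$ and generates the field $E$ over $k$. Let $a,J\geqslant0$ be integers and let $q$ be a power of $p$. Assume that
\begin{enumerate}
\item $H^0(X,\omega_X(aM))\neq0$ and $a+2J+1\leqslant q$,
\item $\cV^J$ spans $E$ as a vector space over $E^q$.
\end{enumerate}
Then the ratios of the sections of $\omega_X(M)$ generate $E$ over $k$.
\end{lemma}

\begin{proof}
Let $\Tr$ be the trace of the $q$-th power Frobenius on rational top forms; see~\cite[Section 3]{MS14}. It is a non-zero additive map satisfying $\Tr(u^q\eta)=u\Tr(\eta)$ for $u\in E$, and it sends $H^0(X,\omega_X(qM))$ to $H^0(X,\omega_X(M))$. Fix $0\neq\theta\in H^0(X,\omega_X(aM))$. By (1), $\Tr(\theta g)$ is a section of $\omega_X(M)$ for every $g\in\cV^{2J+1}$.

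By (2), we may choose a basis $(g_\alpha)$ of $E$ over $E^q$ inside $\cV^J$. Consider the square matrix of forms $\Tr(\theta g_\alpha g_\beta)$. Its rows are linearly independent over $E$. Indeed, suppose that $\sum_\alpha u_\alpha\Tr(\theta g_\alpha g_\beta)=0$ for all $\beta$. Then $g=\sum_\alpha u_\alpha^qg_\alpha$ satisfies $\Tr(\theta gE)=0$, so that $g=0$ and all $u_\alpha$ vanish. In particular, $\omega_X(M)$ has a non-zero section $\sigma$. Let $E_0\subset E$ be the subfield generated over $k$ by the ratios of sections of $\omega_X(M)$. Then $B=\bigl(\Tr(\theta g_\alpha g_\beta)/\sigma\bigr)$ is an invertible matrix over $E_0$.

Let $\ell\in\cV$, and write $\ell g_\alpha=\sum_\beta u_{\alpha\beta}^q\,g_\beta$ with $u_{\alpha\beta}\in E$. The product $(u_{\alpha\beta})\cdot B$ has entries $\Tr(\theta\ell g_\alpha g_\beta)/\sigma\in E_0$. Hence $u_{\alpha\beta}\in E_0$. Thus multiplication by $\ell$ on $E$, as an $E^q$-linear map, is given by a matrix over $E_0^q$. The $q$-th power of this matrix is the scalar $\ell^q$. Therefore $\ell^q\in E_0^q$, that is, $\ell\in E_0$. Since $\cV$ generates $E$, we conclude that $E_0=E$.
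\end{proof}

We will use two facts about test ideals. Let $\fa$ be a non-zero ideal on a smooth affine variety $W$, and let $t>0$ be rational.

\smallskip
(i) In characteristic $p$, over a perfect field, the test ideal $\tau(\fa^t)$ is the smallest ideal $\fb$ such that $\fa^{\lceil tq\rceil}\subset\fb^{[q]}$, for every sufficiently large power $q$ of $p$. This description is compatible with localization; see~\cite[Section 2]{BMS08}.

\smallskip
(ii) In characteristic zero, spread $W$, $\fa$ and $\cJ(\fa^t)$ out over a finitely generated subring $\Lambda$ of the ground field. Then $\tau(\fa_s^t)=\cJ(\fa^t)_s$ for all closed points $s$ in a dense open subset of $\Spec(\Lambda)$; see~\cite[Theorem 6.8]{HY03}.

\begin{proposition}\label{prop.birational}
Suppose that~\eqref{e.star} holds for some non-zero $f\in R_j$ at a point $x$ which is generic over $K$. Then $|K_X+M|$ defines a birational map.
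\end{proposition}

\begin{proof}
We may replace $K$ by its algebraic closure in $\Omega$. Since $M$ is big, there exists $a\geqslant0$ such that $H^0(X,\omega_X(aM))\neq0$.

The coordinates of $x$ and the coefficients of $f$ generate the function field of a smooth affine $K$-variety $T$. After shrinking $T$, the point $x$ defines a dominant morphism $T\to U$, and $f\in\cO(T)\otimes_K\cV^j$. Let $\Gamma\subset T\times U$ be the graph of this morphism, and let $I$ be its ideal. The local ring of $T\times U$ along $\Gamma$ is the local ring of $U_{K(T)}$ at $x$. So~\eqref{e.star} says that, at the generic point of $\Gamma$, the ideal $\cJ(f^{1/N})$ is trivial and the ideal $\cJ((fI^b)^{1/N})$ is not.

Assume that $|K_X+M|$ does not define a birational map. Thus it is empty, or its image has dimension less than $n$, or it defines a map of degree at least $2$. Spread out all the data and reduce at a general closed point, with finite residue field $k$ of characteristic $p$. The formation of $H^0(X,\omega_X(M))$ commutes with general reduction, so our assumption persists. We may also assume that $X$ and $T$ remain smooth and geometrically integral, that $T\to U$ remains dominant, that $\cV$ still generates the function field of $X$, and that $H^0(X,\omega_X(aM))\neq0$. For the rest of the proof we work over $k$, keeping the same notation.

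Set $E=k(X)$ and $E'=k(T)$, so that $E\subset E'$. The local ring $(\cO,\fn)$ of $T\times U$ along $\Gamma$ is the localization of $E'\otimes_kE$ at the kernel of the multiplication map to $E'$. The ideal $\fn$ is generated by the elements
\begin{equation}\label{e.generators}
1\otimes\ell-\ell\otimes1,\qquad\ell\in\cV.
\end{equation}
Let $q$ be a large power of $p$, and set $c=\lceil q/N\rceil$ and $J=(j+b)c$. By (i) and (ii),
\[
f^c\notin\fn^{[q]}\qquad\text{and}\qquad f^c\,\fn^{bc}\subset\fn^{[q]}.
\]
Multiply $f^c$ by as many elements of the form~\eqref{e.generators} as possible while staying outside $\fn^{[q]}$. Fewer than $bc$ factors are used. We obtain an element $g\in E'\otimes_k\cV^J$ whose image is a non-zero element of the socle of
\[
\cO/\fn^{[q]}=E'\otimes_{E^q}E.
\]

Let $z_1,\dots,z_n$ be a separating transcendence basis of $E/k$. The monomials $z^\alpha$ with $0\leqslant\alpha_i\leqslant q-1$ form a basis of $E$ over $E^q$. The socle of $E'\otimes_{E^q}E$ is the $E'$-line spanned by
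\[
\delta=\prod_{i=1}^n(1\otimes z_i-z_i\otimes1)^{q-1}=\sum_\alpha z^{\alpha^*}\otimes z^\alpha,\qquad\text{where }\alpha_i^*=q-1-\alpha_i.
\]
Suppose that $\psi\colon E\to E^q$ is an $E^q$-linear form which vanishes on $\cV^J$. Then the $E'$-linear form $\mathrm{id}\otimes\psi$ kills $g$, and hence $\delta$. That is, $\sum_\alpha z^{\alpha^*}\psi(z^\alpha)=0$ in $E$, which forces $\psi=0$. We conclude that $\cV^J$ spans $E$ over $E^q$.

Since $2(j+b)<N$, we have $a+2J+1\leqslant q$ for large $q$. By Lemma~\ref{lem.gram}, $|K_X+M|$ defines a birational map over $k$. This is a contradiction.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm.adjoint}]
Suppose that (2) fails. Let $d_r$ be the least integer greater than $\bigl(2n(1+\frac1r)\bigr)^r$. Then every fibration of $X$ over $K$ of relative dimension $r$ has $M$-degree at least $d_r$. Choose $\kappa>2$ so close to $2$ that $d_r>\bigl(\kappa n(1+\frac1r)\bigr)^r$ for $r=1,\dots,n$. By Proposition~\ref{prop.degree}, $V_m(x)=\{x\}$ for some $m$ and some $x$ which is generic over $K$. Now (1) follows from Lemma~\ref{lem.point} and Proposition~\ref{prop.birational}.
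\end{proof}

\section{Proofs of Theorems~\ref{thm.main} and~\ref{thm.abelian}}\label{sect.main}

The inductive step holds for every uniruled variety.

\begin{proposition}\label{prop.uniruled}
Let $X$ be a smooth projective uniruled $K$-variety of dimension $n\geqslant1$. Then there exists a fibration $X\dashrightarrow Y$ over $K$, of some relative dimension $r\geqslant1$, whose generic fibre is birational over $K(Y)$ to a subvariety of a projective space of degree at most $\bigl(2n(1+\frac1r)\bigr)^r$.
\end{proposition}

\begin{proof}
Let $C$ be a free rational curve on $X_{\overline K}$. Then $(K_X\cdot C)<0$, and $(D\cdot C)\geqslant0$ for every effective divisor $D$; see~\cite[Sections II.3 and IV.1]{Kol96}. Consider all pairs $(\pi,M)$, defined over $K$, where $\pi\colon X'\to X$ is a birational morphism from a smooth projective variety, and $M$ is a base point free divisor on $X'$ such that $|M|$ defines a birational morphism. Choose a pair for which the non-negative integer $(\pi_*M\cdot C)$ is minimal.

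Suppose that $|K_{X'}+M|$ defines a birational map. Resolving its base locus, we obtain $\mu\colon X''\to X'$ such that $\mu^*(K_{X'}+M)\sim M'+D'$, where $D'$ is effective and $(\pi\mu,M')$ is another pair as above. Pushing forward to $X$ gives
\[
\bigl((\pi\mu)_*M'\cdot C\bigr)\leqslant(K_X\cdot C)+(\pi_*M\cdot C)<(\pi_*M\cdot C),
\]
contrary to our choice. Therefore alternative (2) of Theorem~\ref{thm.adjoint} holds for $X'$ and $M$. The morphism defined by $|M|$ maps the generic fibre of the resulting fibration birationally onto a subvariety whose degree is the $M$-degree of the fibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
We argue by induction on $n$; the case $n=0$ is trivial. Let $X\dashrightarrow Y$ be as in Proposition~\ref{prop.uniruled}, with $Y$ smooth and projective, and set $F=K(Y)$. A general linear projection of the generic fibre to $\bP^r_F$ gives elements $z_1,\dots,z_r\in K(X)$, algebraically independent over $F$, such that
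\[
[K(X):F(z_1,\dots,z_r)]\leqslant\bigl(2n(1+\tfrac1r)\bigr)^r.
\]
The variety $Y$ is dominated by $X$, and hence is rationally connected. By induction, $F$ has degree at most $(2(n-r+1))^{n-r}$ over a purely transcendental extension of $K$. Therefore
\[
\irr_K(X)\leqslant2^n\Bigl(\frac{n(r+1)}r\Bigr)^r(n-r+1)^{n-r}.
\]
The arithmetic mean of $r$ copies of $n(r+1)/r$ and $n-r$ copies of $n-r+1$ equals
\[
n+1-\frac{(r-1)(n-r)}n\leqslant n+1.
\]
By the inequality of arithmetic and geometric means, $\irr_K(X)\leqslant(2n+2)^n$.

Finally, $\bP^n(K)$ is Zariski dense in $\bP^n_K$. The fibres of $X\dashrightarrow\bP^n_K$ over general $K$-points give a dense set of closed points of degree at most $(2n+2)^n$.
\end{proof}

To deduce Theorem~\ref{thm.abelian}, we twist by a torsor over a field of iterated Laurent series, as in~\cite[Section 3]{ORS26}. Let $k$ be an algebraically closed field of characteristic zero, and let $A$ be a finite abelian group generated by $s$ elements. The absolute Galois group of $k_s=k(\!(t_1)\!)\dots(\!(t_s)\!)$ is isomorphic to $\widehat\bZ^s$, so there exists a Galois field extension $E/k_s$ with group $A$. If $A$ acts on a projective $k$-variety $X$, we write ${}^EX=(X\times_k\Spec(E))/A$. This is a $k_s$-form of $X$.

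\begin{lemma}\label{lem.twist}
If ${}^EX$ has a closed point of degree $d$, then some subgroup of $A$ of index dividing $d$ fixes a point of $X$.
\end{lemma}

\begin{proof}
Let $L$ be the residue field of the closed point, and let $EL$ be a compositum. Then $A'=\Gal(EL/L)$ is a subgroup of $A$ of index $[E\cap L:k_s]$, which divides $d$. The closed point gives an $A'$-equivariant morphism $\Spec(EL)\to X$. The henselian valuation of rank $s$ on $k_s$ has a unique extension to $EL$. This extension is $A'$-invariant and has residue field $k$. Since $X$ is proper, the morphism extends to the valuation ring, and the image of the closed point is fixed by $A'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.abelian}]
Apply Theorem~\ref{thm.main} to the $k_s$-variety ${}^EX$, and use Lemma~\ref{lem.twist}.
\end{proof}

\begin{corollary}\label{cor.applications}
Let $K$ be a field of characteristic zero, and set $N=(2n+2)^n$.
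\begin{enumerate}
\item Let $X\to Z$ be a dominant morphism of projective $K$-varieties whose generic fibre is smooth and rationally connected of dimension $n$. Then $X\to Z$ has a rational multisection of degree at most $N$, and $\irr_K(X)\leqslant N\irr_K(Z)$.
\item Every $n$-dimensional homogeneous space of a connected affine $K$-group has a closed point of degree at most $N$.
\item Let $\mathcal X$ be a proper scheme over a discrete valuation ring with fraction field $K$ and arbitrary residue characteristic. If $\mathcal X_K$ is a smooth projective rationally connected $n$-fold, then the special fibre of $\mathcal X$ has a closed point of degree at most $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm.main} over $K(Z)$. In (2), a smooth projective compactification is unirational over $\overline K$, hence rationally connected, and we use the density assertion of Theorem~\ref{thm.main}. For (3), take the closure in $\mathcal X$ of a closed point of $\mathcal X_K$ of degree $d\leqslant N$. It is finite and flat of degree $d$ over the base.
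\end{proof}

\section{Lower bounds and open questions}\label{sect.lower}

The following proposition is well known. We include a proof because it shows how far Theorems~\ref{thm.main} and~\ref{thm.abelian} can be from optimal.

\begin{proposition}\label{prop.lower}
\begin{enumerate}
\item Neither Theorem~\ref{thm.main} nor Theorem~\ref{thm.abelian} remains true if $(2n+2)^n$ is replaced by a number less than $2^n$.
\item Formula~\eqref{e.tau} holds, and $(2n+2)^n\leqslant(2e)^n\tau_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p$ be a prime and let $a=\lfloor n/(p-1)\rfloor$. The group $(\bZ/p\bZ)^2$ acts on $\bP^{p-1}_\bC$ without fixed points, through the irreducible $p$-dimensional representation of the Heisenberg group. Let $A=(\bZ/p\bZ)^{2a}$ act factor by factor on
\[
X=(\bP^{p-1})^a\times\bP^{\,n-a(p-1)},
\]
trivially on the last factor. The stabilizer of every point has index divisible by $p^a$. By Lemma~\ref{lem.twist}, every closed point of ${}^EX$ has degree divisible by $p^a$. Taking $p=2$ proves (1). Letting $p$ vary shows that the product in~\eqref{e.tau} divides $\tau_n$.

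Conversely, this product is the denominator of the $n$-th Todd polynomial~\cite[Lemma 1.7.3]{Hir66}. If $X$ is smooth, projective and rationally connected, then $\chi(X,\cO_X)=1$. By Riemann--Roch, the product is then an integral combination of Chern numbers of $X$, and hence is divisible by $\ind(X)$. This proves~\eqref{e.tau}.

Finally, $n!$ divides $\tau_n$ by Legendre's formula, and $(n+1)^n/n!=\prod_{i=1}^n(1+1/i)^i\leqslant e^n$.
\end{proof}

\begin{question}\label{question.exponential}
Is there a constant $C$ such that every smooth projective rationally connected $n$-fold over a field of characteristic zero has a closed point of degree at most $C^n$?
\end{question}

We do not know the answer, even for the varieties ${}^EX$ of Section~\ref{sect.main}.

\begin{remark}
The fibration constructed in Lemma~\ref{lem.fibration} has a generic fibre which is geometrically reduced because $K$ has characteristic zero. We also use log resolutions in Lemmas~\ref{lem.sum} and~\ref{lem.existence}. Apart from Corollary~\ref{cor.applications}(3), our arguments therefore leave open whether separably rationally connected varieties in positive characteristic have closed points of degree bounded in terms of the dimension.
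\end{remark}

\end{document}
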